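\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{\bfseries $\beta$-Plancherel measures and the edge of\\ Gaussian $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choose a partition $\lambda$ of $n$ with probability proportional to $(f^\lambda)^\beta$, where $f^\lambda$ counts the standard tableaux of shape $\lambda$. In 2001 Baik and Rains conjectured that the rows of $\lambda$ behave like the particles of the Gaussian $\beta$-ensemble. We prove this for the longest rows and every $\beta>0$: the variables $(\lambda_i-2\sqrt n)/n^{1/6}$ converge jointly, at a polynomial rate, to the Airy$_\beta$ process. In particular the first row obeys the Tracy--Widom $\beta$ law. For a partition which maximizes $f^\lambda$, the same quantities converge to the zeros of the Airy function. The proofs use no loop equations. They also give rigidity and edge universality for discrete Coulomb gases at every temperature.

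\noindent
{\bf MSC-class}: primary 60C05; secondary 60B20, 05E10
\end{abstract}

\section{Introduction}

The rows of a large random Young diagram often imitate the eigenvalues of a large random matrix. The basic example is the Plancherel measure $(f^\lambda)^2/n!$ on partitions of $n$. Under it the variables $(\lambda_i-2\sqrt n)/n^{1/6}$ have the same joint limit as the largest eigenvalues of a GUE matrix \cite{BDJ,BOO,J,Ok}. The GUE is the case $\beta=2$ of the Gaussian $\beta$-ensemble (G$\beta$E), and two deformations of the Plancherel measure have been proposed as counterparts of the G$\beta$E.

The first is the Jack measure with parameter $2/\beta$. Matsumoto \cite{Mat} showed that it converges to the traceless G$\beta$E when the number of rows is bounded. Without this bound, Guionnet and Huang \cite{GH} obtained the Tracy--Widom $\beta$ limit for $\beta\ge1$; see also \cite{X}. Their proof rests on Nekrasov's loop equations \cite{BGG}, which require the interaction to be a particular ratio of gamma functions.

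The second deformation comes from Regev's theorem \cite{Re1}, of which \cite[\S5]{Mat} contains a short proof. It says that the sum of $(f^\lambda)^\beta$ over partitions with boundedly many rows is governed by a G$\beta$E integral. This led Baik and Rains to define the \emph{$\beta$-Plancherel measure}
\begin{equation}\label{eq:measure}
\bP_n^\beta(\lambda)=\frac{(f^\lambda)^\beta}{\sum_{|\mu|=n}(f^\mu)^\beta}
\end{equation}
on all partitions of $n$ (\cite[\S1]{BR1}, \cite[\S4.2]{BR2}). For $\beta=1$ they proved that the first two rows fluctuate like the two largest GOE eigenvalues; see \cite{FNR} for further rows. They conjectured that the correspondence with the G$\beta$E holds for every $\beta>0$. Regev \cite{Re2} studied the restriction of \eqref{eq:measure} to a fixed hook. For the measure itself, the conjecture has to our knowledge been open for every $\beta\ne1,2$. For general $\beta$ no determinantal structure, RSK description or loop equation is known.

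Our goal is to prove the conjecture in the regime which Baik and Rains treated for $\beta=1$, that of the longest rows. We do so for all $\beta>0$, with a rate of convergence, and we show that the longest rows and the longest columns become independent. We make no claim about limit laws in the bulk of the diagram.

The main tool is a rigidity theorem: the diagram stays within $O(\log^4n)$ boxes of the Logan--Shepp--Vershik--Kerov curve \cite{LS,VK}. This holds also for $\beta=\infty$, that is, for the largest irreducible representations of the symmetric group. Aggarwal and Elboim \cite{AE} recently proved that their dimension is $\sqrt{n!}\,e^{-(\mathfrak d+o(1))\sqrt n}$ for some constant $\mathfrak d$. They pointed out the lack of rigidity estimates in the absence of loop equations. We show that the first rows of these extremal diagrams are located at the zeros of the Airy function.

The proof has three parts. First, a typical partition cannot be improved much by moving one particle, and the maximum principle turns this into rigidity. Passing from a bound on a potential to a discrepancy bound is classical for Fekete points \cite{AB}. Related one-particle arguments and maximum principles for continuous Coulomb gases appear in \cite{AR,T}. Second, we condition on all but the first particles and compare with the G$\beta$E. This strategy is that of \cite{BEY,GH}. We carry it out by a monotone coupling in the manner of Holley \cite{H}, which needs no restriction on $\beta$; see \cite{AH} for a use of monotonicity at the edge of tilings. Third, we remove the constraint $|\lambda|=n$ by translating a long block of rows, which changes the size of a partition at almost no cost.

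The results are stated in \S\ref{sec:main}, and \S\ref{sec:RSK} gives combinatorial consequences. The main proof is in \S\ref{sec:proof}. In \S\ref{sec:max} we treat $\beta=\infty$. In \S\ref{sec:gas} we apply the same technique to discrete Coulomb gases with general potentials.

The letters $C,c$ denote positive constants which may change from line to line. They may depend on $\beta$ and on other fixed data. The integers $n,N,M$ are always assumed sufficiently large.

\section{Main results}\label{sec:main}

\subsection{$\beta$-Plancherel measures}

Let $\cP_n$ be the set of partitions of $n$, and write $\lambda'$ for the conjugate of $\lambda$. We use the hook formula in the following form \cite[Chapter 3]{Sa}. If $\lambda$ is a partition of any size with at most $n$ rows, and $x_i=\lambda_i-i$, then
\begin{equation}\label{eq:hook}
\frac{f^\lambda}{|\lambda|!}=\frac{\prod_{1\le i<j\le n}(x_i-x_j)}{\prod_{i=1}^n(x_i+n)!}.
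\end{equation}
We call $\lambda\in\cP_n$ a \emph{maximizer} if $f^\lambda=\max_{\mu\in\cP_n}f^\mu$. The limit shape is described by the density $\rho_{\sqrt n}$, where
$$
\rho_t(x)=\begin{cases}1&x\le-2t,\\ \frac1\pi\arccos\frac{x}{2t}&|x|\le2t,\\ 0&x\ge2t.\end{cases}
$$

\subsection{Gaussian $\beta$-ensembles}

We normalize the G$\beta$E as the law on $x_1>\dots>x_N$ with density proportional to
$$
\prod_{i<j}(x_i-x_j)^\beta\prod_ie^{-\beta x_i^2/(4N)}.
$$
Put $\rho^{\rm sc}_N(x)=\sqrt{(4N^2-x^2)_+}/(2\pi N)$. We need two known facts, both valid for every $\beta>0$.

\begin{itemize}
\item[(G1)] (Ram\'irez, Rider and Vir\'ag \cite[Theorem 1.1]{RRV}.) As $N\to\infty$, the sequence $\bigl((x_i-2N)/N^{1/3}\bigr)_{i\ge1}$ converges in finite-dimensional distributions to a sequence $A_1>A_2>\cdots$. The numbers $-A_i$ are the eigenvalues of the stochastic Airy operator $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'(x)$ on the half-line.
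\item[(G2)] (Bourgade, Erd\H os and Yau \cite[Theorem 2.4]{BEY}, written in terms of the counting function.) For every $\delta>0$ there is $c>0$ such that, with probability at least $1-e^{-N^c}$,
$$
x_1\le2N+N^{1/3+\delta},\qquad
\sup_x\Bigl|\#\{i:x_i\ge x\}-\int_x^\infty\rho_N^{\rm sc}\Bigr|\le N^\delta .
$$
\end{itemize}

The sequence $(A_i)$ is the \emph{Airy$_\beta$ process}, and $F_\beta(s)=\bP(A_1\le s)$ is the Tracy--Widom $\beta$ distribution.

\subsection{Main theorems}

\begin{thm}\label{thm:main}
Let $0<\beta<\infty$. A partition $\lambda$ with law $\bP_n^\beta$ can be coupled with two independent Airy$_\beta$ processes $(A_i)$ and $(A_i')$ so that, with probability at least $1-Cn^{-1/800}$,
$$
\Bigl|\frac{\lambda_i-2\sqrt n}{n^{1/6}}-A_i\Bigr|+\Bigl|\frac{\lambda'_i-2\sqrt n}{n^{1/6}}-A'_i\Bigr|\le Cn^{-1/800}
\qquad\text{for all }i\le n^{1/200}.
$$
Any fixed number of the scaled rows and columns converge in joint distribution and with all mixed moments.
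\end{thm}

\begin{thm}\label{thm:rigid}
Let $0<\beta<\infty$. With $\bP_n^\beta$-probability at least $1-e^{-\log^3n}$ we have
$$
\sup_{x\in\bR}\Bigl|\#\{i\ge1:\lambda_i-i\ge x\}-\int_x^\infty\rho_{\sqrt n}\Bigr|\le C\log^4n
$$
and $\lambda_1,\lambda_1'\le2\sqrt n+Cn^{1/6}\log^2n$. The same bounds hold for every maximizer.
\end{thm}

\begin{thm}\label{thm:max}
Let $\fa_1=-2.338\ldots>\fa_2>\cdots$ be the zeros of the Airy function. Every maximizer $\lambda\in\cP_n$ satisfies
$$
\Bigl|\frac{\lambda_i-2\sqrt n}{n^{1/6}}-\fa_i\Bigr|\le Cn^{-1/800}\qquad\text{for all }i\le n^{1/200}.
$$
\end{thm}

We have not tried to optimize the exponents.

\section{Regev's sums and the RSK correspondence}\label{sec:RSK}

Let $\cP_n(d)$ be the set of partitions of $n$ with at most $d$ rows. Regev's theorem concerns fixed $d$. The number of rows is $\lambda_1'$, so Theorem \ref{thm:main} describes the range of $d$ in which Regev's sum becomes comparable with the full sum.

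\begin{cor}
Let $\beta>0$, let $s$ be a continuity point of $F_\beta$, and put $d=\lfloor2\sqrt n+sn^{1/6}\rfloor$. Then
$$
\lim_{n\to\infty}\frac{\sum_{\lambda\in\cP_n(d)}(f^\lambda)^\beta}{\sum_{\lambda\in\cP_n}(f^\lambda)^\beta}=F_\beta(s).
$$
\end{cor}

For an integer $\beta$, the number $(f^\lambda)^\beta$ counts $\beta$-tuples of tableaux. This gives the following.

\begin{cor}
Fix an integer $k\ge1$. Choose uniformly a $k$-tuple of standard tableaux with $n$ boxes and a common shape $\lambda$. Then $(\lambda_1-2\sqrt n)/n^{1/6}$ and $(\lambda'_1-2\sqrt n)/n^{1/6}$ converge to independent variables with distribution $F_k$.
\end{cor}

For $k=1$ and $k=2$, the RSK correspondence identifies these tuples with involutions and with permutations. Then $\lambda_1$ and $\lambda_1'$ are the lengths of the longest increasing and decreasing subsequences \cite[Chapter 3]{Sa}. The marginal limits in these two cases are those of \cite{BR1} and \cite{BDJ}.

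\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rigid}}\label{sec:proof}

Steps 1 and 2 prove Theorem \ref{thm:rigid}. Steps 3 and 4 show that a gas placed in front of a rigid configuration is close to the Airy$_\beta$ process. Steps 5 and 6 remove the constraint on the size.

\subsection{Step 1}

This step concerns a general lattice gas. Let $I$ be an interval of length $R\ge2$ with integer endpoints. A \emph{site} is an integer $a$ with $[a,a+1]\subset I$, and $[a,a+1]$ is its \emph{cell}. Let $\rho:I\to[0,1]$ have integer mass $N$. Let $V:I\to\bR$ be such that
$$
\Phi(x)=\int_I\log|x-y|\,\rho(y)\,dy-V(x)
$$
satisfies
\begin{equation}\label{eq:EL}
\Phi\ge0\ \text{ on }\supp\rho,\qquad \Phi\le0\ \text{ on }\supp(1-\rho).
\end{equation}
Let $v$ be a function on sites with $|v(a)-V(x)|\le C\log R$ for all $x$ in the cell of $a$. A set $S$ of $N$ sites has the weight
$$
w(S)=\prod_{a,b\in S,\ a>b}(a-b)\prod_{a\in S}e^{-v(a)}.
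$$
The cells of the sites of $S$ are \emph{occupied}, and the others are \emph{empty}. Let $\chi$ be the indicator function of the occupied cells, and put
$$
\nu=\chi-\rho,\qquad D(z)=\int_I\log|z-y|\,\nu(y)\,dy .
$$
Since $|\nu|\le1$ and $\int\nu=0$, the function $D$ is continuous on the Riemann sphere. It is harmonic off $\supp\nu$, and $D(\infty)=0$.

Let $S^{a\to b}$ be obtained by replacing $a\in S$ with a site $b\notin S$. For $x$ in the cell of $a$ and $x'$ in the cell of $b$ we have
\begin{equation}\label{eq:move}
\log\frac{w(S^{a\to b})}{w(S)}=(D+\Phi)(x')-(D+\Phi)(x)+O(\log R).
\end{equation}
Indeed, replacing a particle at distance $k$ by its cell causes an error $O(1/k)$, and the cell of $a$ contributes $O(\log R)$.

For $s\ge0$, call $S$ \emph{$s$-stable} if $w(S^{a\to b})\le e^sw(S)$ for all $a,b$. For fixed $a,b$ the map $S\mapsto S^{a\to b}$ is injective. Hence the probability measure $\bQ$ proportional to $w^\beta$ satisfies
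\begin{equation}\label{eq:stable}
\bQ(S\text{ is not $s$-stable})\le R^2e^{-\beta s}.
\end{equation}

\begin{lem}\label{lem:max}
Let $S$ be $s$-stable and put $\sigma=s+C\log R$, with $C$ large. Then:
\begin{enumerate}
\item[(i)] $|D|\le\sigma$ everywhere;
\item[(ii)] $\Phi\ge-\sigma$ on the occupied cells, and $\Phi\le\sigma$ on the empty cells;
\item[(iii)] $\bigl|\int_x^\infty\nu\bigr|\le C\sigma\log R$ for all $x$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\nu=0$, everything follows from \eqref{eq:EL}. Otherwise its positive and negative parts $\nu_\pm$ are both nonzero. The function $D$ is subharmonic on the sphere off $\supp\nu_-$, so it attains its maximum at some $x'\in\supp\nu_-$. Likewise it attains its minimum at some $x\in\supp\nu_+$.

The point $x'$ lies in an empty cell and in $\supp\rho$. The point $x$ lies in an occupied cell and in $\supp(1-\rho)$. By \eqref{eq:EL}, \eqref{eq:move} and stability,
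$$
\max D\le(D+\Phi)(x')\le(D+\Phi)(x)+\sigma\le\min D+\sigma .
$$
Since $D(\infty)=0$, this proves (i). For any $y$ in an occupied cell, stability gives $(D+\Phi)(y)\ge(D+\Phi)(x')-\sigma\ge\max D-\sigma$. Thus $\Phi(y)\ge-\sigma$. Empty cells are treated in the same way, using $x$. This proves (ii).

In the upper half-plane $D$ has the harmonic conjugate $\widetilde D(z)=\int\arg(z-y)\nu(y)\,dy$, whose boundary value at $x$ is $\pi\int_x^\infty\nu$. Let $x\in I$. From $|\nu|\le1$ and $\int\nu=0$ we get
$$
\Bigl|\widetilde D(x+\mathrm i)-\pi\int_x^\infty\nu\Bigr|\le C\log R,\qquad|\widetilde D(x+\mathrm iR^2)|\le1 .
$$
By (i) and the gradient estimate for harmonic functions, $|\nabla\widetilde D(x+\mathrm iu)|=|\nabla D(x+\mathrm iu)|\le C\sigma/u$. Integration over $1\le u\le R^2$ gives (iii).
\end{proof}

\subsection{Step 2}

Let $\cB\supset\cP_n$ be the set of partitions contained in the $n\times n$ square. The map $\lambda\mapsto\{\lambda_i-i:i\le n\}$ identifies $\cB$ with the sets of $n$ sites of $I=[-n,n]$. For $\sqrt n/2\le t\le\sqrt n$, put $G(u)=u\log|u|-u$ and
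$$
\rho=\rho_t|_I,\qquad v(x)=\log\Gamma(x+n+1)-x\log t,\qquad V(x)=G(x+n)-x\log t .
$$
Stirling's formula gives the required bound on $v-V$. By \eqref{eq:hook}, $w(\lambda)$ is a constant multiple of $t^{|\lambda|}f^\lambda/|\lambda|!$. Therefore $\bP_n^\beta=\bQ(\,\cdot\mid\cP_n)$.

Let $\xi$ have the arcsine law on $[-2t,2t]$, so that $\rho_t(y)=\bP(\xi>y)$. Then $\rho$ has mass $n$, and $\int_I\log|x-y|\rho(y)\,dy=G(x+n)-\bE G(x-\xi)$. So $\Phi(x)=x\log t-\bE G(x-\xi)$ is odd. The classical formula for the potential of the arcsine law gives
\begin{equation}\label{eq:Phi}
\Phi'(x)=\log t-\bE\log|x-\xi|=\begin{cases}0&|x|\le2t,\\-\operatorname{arccosh}\frac{|x|}{2t}&|x|\ge2t.\end{cases}
\end{equation}
Thus \eqref{eq:EL} holds. Also $|\Phi(x)|\ge c(|x|-2t)^{3/2}t^{-1/2}$ for $2t\le|x|\le3t$. The last occupied site is $\lambda_1-1$ and the first empty site is $-\lambda_1'$. By Lemma \ref{lem:max}(ii), an $s$-stable $\lambda$ with $\sigma=o(t)$ satisfies
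\begin{equation}\label{eq:first}
\lambda_1,\lambda_1'\le2t+Ct^{1/3}\sigma^{2/3}.
\end{equation}

\begin{lem}\label{lem:size}
There is $t=\sqrt n-O(\log n)$ such that
$$
\bQ(\cP_n)\ge e^{-C\log^3n},\qquad\max_{\cP_n}w\ge e^{-C\log^3n}\max_{\cB}w .
$$
\end{lem}

\begin{proof}
Put $s_0=3\beta^{-1}\log(2n)$. By \eqref{eq:stable}, the $s_0$-stable partitions have $\bQ$-measure at least $1/2$. They include the points where $w$ is maximal on $\cB$. Let $\lambda$ be $s_0$-stable, so that $\sigma=O(\log n)$.

By \eqref{eq:first}, $\supp\nu\subset[-3t,3t]$. On the circle $|z|=4t$ we therefore have $|\int\nu(y)(z-y)^{-1}dy|=|\nabla D(z)|\le C\sigma/t$. Since $\bE\xi^2=2t^2$, we have $|\lambda|-t^2=\int y\,\nu(y)\,dy$. Cauchy's formula now yields
$$
\bigl||\lambda|-t^2\bigr|\le C_1t\log n,
$$
with $C_1\ge1$ independent of $t$. Choose $t=\sqrt n-C_1\log n$. Then $n-|\lambda|$ lies between $C_1t\log n$ and $4C_1t\log n$. So it is a sum of $O(\log n)$ integers from $[t/2,t]$.

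For each summand $k$ in turn, we move one particle $k$ steps to the right. A move changes $\int_x^\infty\nu$ by at most $1$, and changes $D$ on $I$ by $O(\log n)$. By Lemma \ref{lem:max}, both quantities remain $O(\log^2n)$ throughout.

Let $J$ be the set of integers in $[-t,-1]$. We have $\rho_t(y)-\rho_t(y+k)\ge c$ on $[-t,0]$, so $J$ contains more particles than $J+k$. Hence there is an occupied $a\in J$ with $a+k$ empty, and we move the smallest such $a$. Since $\Phi=0$ on $[-2t,2t]$, \eqref{eq:move} shows that $\log w$ changes by $O(\log^2n)$.

We have assigned to each $s_0$-stable $\lambda$ an element of $\cP_n$ of weight at least $e^{-C\log^3n}w(\lambda)$. The moves can be specified in $e^{O(\log^2n)}$ ways, which bounds the number of preimages of any element. Both claims follow.
\end{proof}

We fix this $t$ from now on. Let $T_{k,h}\lambda$ be the sequence obtained by adding the integer $h$ to each of $\lambda_1,\dots,\lambda_k$. Put $s=C_2\log^3n$ with $C_2$ large. We call $\lambda\in\cP_n$ \emph{regular} if it is $s$-stable and if $w(T_{k,h}\lambda)\le e^sw(\lambda)$ whenever $T_{k,h}\lambda\in\cB$.

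This definition involves at most $7n^2$ injective operations. The argument for \eqref{eq:stable} and Lemma \ref{lem:size} give
\begin{equation}\label{eq:regular}
\bP_n^\beta(\lambda\text{ is not regular})\le7n^2e^{-\beta s+C\log^3n}\le e^{-\log^3n}.
\end{equation}
By the second claim of Lemma \ref{lem:size}, every maximizer is regular.

Apply Lemma \ref{lem:max}(iii) and \eqref{eq:first} to a regular partition. Replacing $t$ by $\sqrt n$ changes $\int_x^\infty\rho_t=\bE(\xi-x)_+$ by $O(\log n)$. This proves Theorem \ref{thm:rigid}.

\subsection{Step 3}

For laws on $\bR^M$, let $\dist$ be the Prokhorov distance for the maximum norm. It is the infimum of those $\delta$ for which some coupling has $\bP(|X-Y|_\infty>\delta)\le\delta$. Given $M$, put
$$
K=M^{15},\quad L=M^{1/20},\quad\eps=M^{-1/4},\quad\gamma_j=-\Bigl(\frac{3\pi j}2\Bigr)^{2/3},\quad\kappa=\frac2\pi|\gamma_K|^{1/2}.
$$
Note that $\int_{\gamma_j}^0\pi^{-1}|u|^{1/2}du=j$ and $\int_{\gamma_K}^0\pi^{-1}|u|^{-1/2}du=\kappa$.

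A sequence $y_1>\dots>y_N$ and a function $W\in C^1[-M,M]$ form an \emph{admissible pair} if there is a density $r$ of mass $N$ on $(-\infty,0]$ with the following properties.
\begin{enumerate}
\item[(a)] $r(u)\le C|u|^{1/2}$ for all $u$, and $\bigl|\pi|u|^{-1/2}r(u)-1\bigr|\le1/K$ for $-10K^{2/3}\le u<0$.
\item[(b)] $y_1\le L^{2/3}$, and $\bigl|\#\{j:y_j\ge u\}-\int_u^0r\bigr|\le L$ for all $u\le0$.
\item[(c)] $\bigl|W'(z)-\int r(u)|u|^{-1}du\bigr|\le M^{-4}$ for $|z|\le M$.
\end{enumerate}

\begin{lem}\label{lem:far}
An admissible pair satisfies
\begin{gather}
|y_j-\gamma_j|\le CLj^{-1/3}\quad(j\le2K),\qquad y_j\le-cj^{2/3}\quad(j\ge M),\label{eq:loc}\\
\sum_{j>K}\frac1{z-y_j}-W'(z)=-\kappa+O(M^{-4})\quad(|z|\le M).\label{eq:far}
\end{gather}
In particular $y_1<y_{M+1}+M$, and $|y_j-\gamma_j|\le\eps/4$ for $M<j\le K$.
\end{lem}

\begin{proof}
By (a) and (b), the number of points in $[\gamma_j,\infty)$ is $j+O(L)$ for $j\le3K$. Together with $y_1\le L^{2/3}$, this gives the first bound in \eqref{eq:loc}. The second follows from $j\le L+C|y_j|^{3/2}$.

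The function $g(u)=1/\max(-u,|\gamma_K|)$ is monotone, with total variation $1/|\gamma_K|$. So (b) gives $\sum_jg(y_j)=\int gr+O(LK^{-2/3})$. By \eqref{eq:loc} and (a) respectively,
\begin{align*}
\sum_jg(y_j)&=\frac K{|\gamma_K|}+\sum_{j>K}\frac1{|y_j|}+O(LK^{-2/3}),\\
\int gr&=\frac K{|\gamma_K|}-\kappa+\int\frac{r(u)}{|u|}\,du+O(K^{-2/3}).
\end{align*}
Replacing $1/|y_j|$ by $1/(z-y_j)$ for all $j>K$ costs $O(M\sum_{j>K}j^{-4/3})=O(M^{-4})$. Now (c) yields \eqref{eq:far}.
\end{proof}

Let $b\in\bR$ and let $U$ be a function on $(b,b+M)$. Put
$$
F(z)=\prod_{1\le i<j\le M}(z_i-z_j)^\beta\prod_{i=1}^Me^{\beta U(z_i)}\qquad\text{if }b+M>z_1>\dots>z_M>b,
$$
and $F(z)=0$ otherwise. Let $\cG(b,U)$ be the law with density proportional to $F$. We write $z_0=b+M$ and $z_{M+1}=b$ for the two walls. Our reference law is
$$
\cG_M=\cG(\gamma_{M+1},U_*),\qquad U_*(z)=\sum_{M<j\le K}\log(z-\gamma_j)-\kappa z .
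$$
It depends only on $M$ and $\beta$.

\begin{lem}\label{lem:compare}
For an admissible pair, put $b=y_{M+1}$ and $U(z)=\sum_{j>M}\log(z-y_j)-W(z)$.
\begin{enumerate}
\item[(i)] We have $\dist(\cG(b,U),\cG_M)\le\eps$.
\item[(ii)] Let $0<\eta\le M^{-17}$. On any translate of $\eta\bZ^M$, the law with weights proportional to $F$ is within distance $2\eps$ of $\cG_M$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We claim that
\begin{equation}\label{eq:sandwich}
U_*'(z+\eps)\le U'(z)\le U_*'(z-\eps),
\end{equation}
each inequality holding wherever both of its sides are defined. By \eqref{eq:far},
$$
U'(z)=\sum_{M<j\le K}\frac1{z-y_j}-\kappa+O(M^{-4}).
$$
For these $j$ we have $z-y_j\ge(z-\eps-\gamma_j)+\eps/2$. So each term of the sum is at most the corresponding term of $U_*'(z-\eps)$. For $j=M+1$ both denominators lie in $(0,M)$, so the difference is at least $\eps/(2M^2)$. This exceeds the error $O(M^{-4})$. The other inequality is proved in the same way.

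Run the Gibbs samplers $Z$ for $\cG(b,U)$ and $Y$ for $\cG_M$. They update the coordinates cyclically, by inverting the conditional distribution functions at common uniform random variables. Start them with $Z_i=Y_i+b-\gamma_{M+1}$. The translates $Y\pm\eps$ are the samplers of the translated laws, driven by the same variables.

Given the other coordinates, $Z_i$ has a density on $(Z_{i+1},Z_{i-1})$ with logarithmic derivative
$$
\beta\sum_{1\le j\le M,\ j\ne i}\frac1{z-Z_j}+\beta U'(z).
$$
Suppose that $Z_j\le Y_j+\eps$ for all $j$; this holds for the walls as well. Then the endpoints of the conditional support of $Z_i$ lie below those for $Y_i+\eps$. On the intersection of the supports, the logarithmic derivatives are ordered in the same way by \eqref{eq:sandwich}. So the conditional laws are stochastically ordered, and the update preserves $Z\le Y+\eps$. It also preserves $Z\ge Y-\eps$.

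Both target densities are bounded, and are positive and continuous on a bounded open convex set. Hence the samplers converge in law to their targets \cite{RS}. This proves (i).

(ii) Let $z^\circ$ be the configuration whose $M+1$ gaps, counting those at the walls, are all equal. They are at least $1/2$. Put $\delta=4\eta$ and $\Lambda z=(1-\delta)z+\delta z^\circ$.

Suppose that $F(z)>0$ and $|z'-\Lambda z|_\infty\le\eta$. Since $\delta/2=2\eta$, each gap of $z'$ is at least $1-\delta$ times the corresponding gap of $z$. The same then holds for all the factors $z_i-z_j$, and for $z_i-y_j$ with $M<j\le K$. There are at most $MK$ such factors. The remaining part of $U$ has derivative $O(M^5)$ by \eqref{eq:far}, and $|z'-z|_\infty\le C\eta M$. Since $\eta MK\le1/M$, we obtain
\begin{equation}\label{eq:contract}
F(z')\ge(1-C/M)F(z).
\end{equation}

Let $[z]$ be the lattice point obtained by rounding each coordinate of $z$ down. By \eqref{eq:contract},
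$$
\int F([z])\,dz=(1-\delta)^M\int F([\Lambda z])\,dz\ge(1-C/M)\int F,
$$
and also $F([z])\le(1+C/M)F(\Lambda z)$. Let $X$ have density proportional to $F([z])$, so that $[X]$ has the lattice law. The two bounds show that the density of $\Lambda X$ is at most $1+C/M$ times that of $\cG(b,U)$. These two laws are therefore within $C/M$ in total variation. Since $|\Lambda X-[X]|_\infty\le C\eta M$, (ii) follows from (i).
\end{proof}

\subsection{Step 4}

\begin{lem}\label{lem:Airy}
The distance between $\cG_M$ and the law of $(A_1,\dots,A_M)$ is at most $C\eps$.
\end{lem}

\begin{proof}
Consider the G$\beta$E with $M^{100}\le N\le M^{200}$. Put $y_i=(x_i-2N)/N^{1/3}$ and
$$
W(z)=\frac{(2N+N^{1/3}z)^2}{4N},\qquad r(u)=\frac1\pi|u|^{1/2}\Bigl(1-\frac{|u|}{4N^{2/3}}\Bigr)_+^{1/2}.
$$
Here $r$ is the rescaled semicircle density, and $\int r(u)|u|^{-1}du=N^{1/3}=W'(0)$. So (a) and (c) hold. By (G2), condition (b) holds with probability at least $1-1/M$.

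Given $(y_j)_{j>M}$ and the event $y_1<y_{M+1}+M$, the first $M$ points have the law $\cG(b,U)$ of Lemma \ref{lem:compare}. This law depends only on $(y_j)_{j>M}$. Hence the law of $(y_1,\dots,y_M)$ is within distance $2\eps$ of $\cG_M$.

Now put $N_l=2^lM^{100}$ and $M_l=\lfloor N_l^{1/100}\rfloor\ge M$ for $l\ge0$. The preceding statement, with $M_l$ in place of $M$, applies to both $N_l$ and $N_{l+1}$. So the laws of $(y_1,\dots,y_M)$ for these two sizes are within $4M_l^{-1/4}$ of each other. The sum of these bounds is $O(\eps)$, and (G1) identifies the limit as $l\to\infty$.
\end{proof}

\subsection{Step 5}

We return to partitions. Put $M=\lfloor n^{1/200}\rfloor$ and $\tau=t^{-1/3}$, so that $\tau\le M^{-33}$. For $\lambda\in\cB$ and $i\le n$, put
$$
y_i(\lambda)=\tau(\lambda_i-i-2t),\qquad W(z)=v(2t+z/\tau),\qquad r(u)=\tau^{-1}\rho(2t+u/\tau).
$$

If $\lambda$ is regular, then $(y(\lambda),W)$ is admissible. Indeed, (a) follows from $r(u)=\pi^{-1}|u|^{1/2}(1+O(\tau^2|u|))$ and $\rho\le1$. Condition (b) follows from Lemma \ref{lem:max}(iii) and \eqref{eq:first}. For (c), we have by \eqref{eq:Phi}
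$$
\tau\int\frac{r(u)}{|u|}\,du=\bE\int_{-n}^\xi\frac{dx}{2t-x}=\log\frac{2t+n}t,
$$
while $v'(x)=\log\frac{x+n}t+O(1/n)$ for $x\ge0$. We also note that $W''=O(\tau^{-2}/n)$ in the corresponding range.

Let $\cA$ be the set of $\mu\in\cB$ with $y_1(\mu)<y_{M+1}(\mu)+M$. Put $g_k(\lambda)=y_k(\lambda)-y_{k+1}(\lambda)$. We call an index $k$ \emph{wide} for $\lambda$ if
$$
M^6\le k<2M^6\quad\text{and}\quad g_k(\lambda)\ge M^{-3}.
$$
For regular $\lambda$, \eqref{eq:loc} shows that the gaps with $M^6\le k<2M^6$ have sum at least $cM^4$. Those which are not wide contribute at most $M^3$ to this sum.

\begin{lem}\label{lem:shift}
Let $\lambda$ be regular and let $k$ be wide for $\lambda$. Let $\mu\in\cA$ satisfy $\mu_i=\lambda_i$ for all $i>M$. If $|h|\tau\le M^{-3}/2$, then $T_{k,h}\mu\in\cA$ and
$$
|\log w(T_{k,h}\mu)-\log w(\mu)|\le CL^2M^3|h|\tau .
$$
\end{lem}

\begin{proof}
Only the $k$th gap changes, and it remains positive. The first row stays below $3t$. Hence $T_{k,h}\mu\in\cA$. The difference to be estimated is $\varphi_\mu(h\tau)-\varphi_\mu(0)$, where
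$$
\varphi_\mu(\theta)=\sum_{i\le k}\Bigl(\sum_{j>k}\log\bigl(y_i(\mu)+\theta-y_j(\mu)\bigr)-W\bigl(y_i(\mu)+\theta\bigr)\Bigr).
$$
Let $|\theta|\le M^{-3}/2$, and consider first $\mu=\lambda$. Then
$$
|\varphi_\lambda''(\theta)|\le1+4\sum_{i\le k<j}(y_i-y_j)^{-2}.
$$
There are $O(L^2)$ pairs with $j-i\le CL$, and each contributes at most $M^6$ to the sum. For the other pairs, \eqref{eq:loc} gives $y_i-y_j\ge c(j-i)j^{-1/3}$, so together they contribute $O(k^{2/3}\log k)$. Thus $|\varphi_\lambda''|\le CL^2M^6$.

Let $\theta_1$ be the largest multiple of $\tau$ not exceeding $M^{-3}/2$. Regularity gives $\varphi_\lambda(\pm\theta_1)\le\varphi_\lambda(0)+s$. By Taylor's formula,
$$
|\varphi_\lambda'(0)|\,\theta_1\le s+CL^2M^6\theta_1^2\le CL^2 .
$$
Therefore $|\varphi_\lambda'(\theta)|\le CL^2M^3$ on the whole interval.

Passing from $\lambda$ to $\mu$ moves the first $M$ points inside $(y_{M+1},y_{M+1}+M)$. By \eqref{eq:loc}, the derivative of $\varphi'(\theta)$ with respect to each of them is $O(1)$ there. Hence $|\varphi_\mu'-\varphi_\lambda'|\le CM^2$, and the lemma follows.
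\end{proof}

\subsection{Step 6}

We now resample the first $M$ rows without regard to the size, and then restore the size by a translation $T_{k,h}$. We show that this procedure almost preserves $\bP_n^\beta$.

Let $M^6\le k<2M^6$. Call $\lambda,\mu\in\cA$ \emph{$k$-equivalent} if $\lambda_i=\mu_i$ for $i>M$ and $\lambda_i\equiv\mu_i\pmod k$ for $i\le M$. Let $\pi_k(\lambda,\cdot)$ be the probability measure proportional to $w^\beta$ on the class of $\lambda$. Put
$$
p(\lambda,k)=g_k(\lambda)\Big/\sum_{M^6\le l<2M^6}g_l(\lambda).
$$

Choose $\lambda$ according to $\bP_n^\beta$, and then $k$ according to $p(\lambda,\cdot)$. Let $E$ be the event that $\lambda$ is regular and $k$ is wide. By \eqref{eq:regular} and the remark before Lemma \ref{lem:shift}, $\bP(E)\ge1-C/M$. Off $E$, put $\lambda^*=\lambda$. On $E$, choose $\mu$ according to $\pi_k(\lambda,\cdot)$, and put
$$
h=\frac{n-|\mu|}k\in\bZ,\qquad\lambda^*=T_{k,h}\mu,\qquad\mu^*=T_{k,h}\lambda .
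$$
Here $|h|\tau\le M^2/k\le M^{-4}$, and $\lambda^*\in\cP_n$.

On $E$, the map $T_{k,h}$ is a bijection from the class of $\lambda$ and $\mu$ onto the class of $\mu^*$ and $\lambda^*$. By Lemma \ref{lem:shift}, it multiplies every weight by $1+O(L^2/M)$. Among the gaps which occur in $p$, only the $k$th differs between $\lambda$ and $\lambda^*$, and its relative change is at most $1/M$. The product $\bP_n^\beta(\lambda)\pi_k(\lambda,\mu)$ is a constant times $w(\lambda)^\beta w(\mu)^\beta$, divided by the sum of $w^\beta$ over the class. It follows that
$$
\bP_n^\beta(\lambda)\,p(\lambda,k)\,\pi_k(\lambda,\mu)\le\Bigl(1+\frac{CL^2}M\Bigr)\bP_n^\beta(\lambda^*)\,p(\lambda^*,k)\,\pi_k(\lambda^*,\mu^*).
$$
The map $(\lambda,k,\mu)\mapsto(\lambda^*,k,\mu^*)$ is injective, because $|\mu^*|=n+kh$ determines $h$. Summing over $k$ and $\mu^*$, we get
$$
\bP(E,\ \lambda^*=\omega)\le(1+CL^2/M)\,\bP_n^\beta(\omega)\qquad(\omega\in\cP_n).
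$$
Hence the law of $\lambda^*$ is within $CL^2/M\le\eps$ of $\bP_n^\beta$ in total variation.

Given $(\lambda,k)$ in $E$, the vector $(y_i(\mu))_{i\le M}$ has the lattice law of Lemma \ref{lem:compare}(ii), with $\eta=k\tau\le2M^{-27}$. Also $y_i(\lambda^*)=y_i(\mu)+h\tau$. So we can construct $Y$ with law $\cG_M$, independent of $\lambda$, such that
$$
\bP\Bigl(\max_{i\le M}|y_i(\lambda^*)-Y_i|>C\eps\Bigr)\le C\eps .
$$
The first $M$ columns of $\lambda^*$ and $\lambda$ coincide, since every altered row is longer than $M$ in both partitions.

Let $\mathcal L$ be the law of $(y_i(\lambda'))_{i\le M}$ under $\bP_n^\beta$. We have shown that the joint law of $(y_i(\lambda))_{i\le M}$ and $(y_i(\lambda'))_{i\le M}$ is within $C\eps$ of $\cG_M\otimes\mathcal L$. Since $f^\lambda=f^{\lambda'}$, the first marginal of this joint law is also $\mathcal L$. Thus $\dist(\mathcal L,\cG_M)\le C\eps$, and the joint law is within $C\eps$ of $\cG_M\otimes\cG_M$.

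For regular $\lambda$ and $i\le M$ we have
\begin{equation}\label{eq:convert}
y_i(\lambda)=\frac{\lambda_i-2\sqrt n}{n^{1/6}}+O(Mn^{-1/6}),
\end{equation}
and likewise for $\lambda'$. Lemma \ref{lem:Airy} now gives the coupling of Theorem \ref{thm:main}.

It remains to treat the moments. Fix $i$ and put $X_n=(\lambda_i-2\sqrt n)/n^{1/6}$. We always have $|X_n|\le n$. By Theorem \ref{thm:rigid}, $|X_n|\le C\log^4n$ outside an event of probability $e^{-\log^3n}$. The coupling then gives $\bP(|A_i|>C\log^4n)\le Cn^{-1/800}$ for all large $n$, so $A_i$ has moments of all orders. Thus every $L^q$-norm of $X_n-A_i$ is $O(\log^4n)$. Since $|X_n-A_i|\le Cn^{-1/800}$ outside an event of probability $Cn^{-1/800}$, the Cauchy--Schwarz inequality shows that these norms tend to zero. The same holds for columns, and the proof of Theorem \ref{thm:main} is complete.

\section{Partitions of maximal dimension}\label{sec:max}

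At zero temperature, the Airy$_\beta$ process is replaced by the classical electrostatic equilibrium of the Airy zeros. We derive it in the form we need.

\begin{lem}\label{lem:zeros}
For $i\le M$ we have $\sum_{j\le K,\,j\ne i}(\fa_i-\fa_j)^{-1}=\kappa+O(M^{-4})$.
\end{lem}

\begin{proof}
We use the asymptotics $\fa_j=-\bigl(\frac{3\pi}2(j-\frac14)\bigr)^{2/3}(1+O(j^{-2}))$, and $\Ai'(z)/\Ai(z)=-\sqrt z+o(1)$ as $z\to+\infty$ \cite[Chapter 11]{Ol}. The number of zeros in $[u,0]$ is $\frac2{3\pi}|u|^{3/2}+O(1)$. So the limit
$$
\Psi(z)=\lim_{J\to\infty}\Bigl(\sum_{j\le J}\frac1{z-\fa_j}-\frac2\pi|\gamma_J|^{1/2}\Bigr)
$$
exists. For $|z|\le M$, stopping at $J=K$ causes an error $O(MK^{-1/3})=O(M^{-4})$. For $z>0$, summation by parts gives
$$
\Psi(z)=\int_0^\infty\frac{\sqrt u}\pi\Bigl(\frac1{z+u}-\frac1u\Bigr)du+O(1/z)=-\sqrt z+O(1/z).
$$
The function $\Ai$ has order $3/2$, so $\Ai'/\Ai-\Psi$ is constant by Hadamard's theorem. Letting $z\to+\infty$, we see that the constant is zero. Finally $\Ai''(\fa_i)=\fa_i\Ai(\fa_i)=0$, so $\Psi(z)-(z-\fa_i)^{-1}\to0$ as $z\to\fa_i$.
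\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
A maximizer $\lambda$ is regular, so Step 5 applies to it. Fix a wide index $k$, and put $\delta_j=y_j-\fa_j$. By Lemma \ref{lem:far}, $|\delta_j|\le\eps/2$ for $M<j\le K$. In view of \eqref{eq:convert}, it suffices to prove that $|\delta_j|\le\eps$ for $j\le M$.

Suppose not, and choose $i\le M$ with $|\delta_i|$ maximal. We treat the case $\delta_i>\eps$. In the other case all directions and inequalities are reversed.

Let $0\le u\le k\tau$ and $z=y_i-u$. Note that $u\le2M^{-27}$, whereas $|\fa_i-\fa_j|\ge cM^{-1/3}$ for $j\ne i$. For $j\le K$ with $j\ne i$ we have
$$
z-y_j=(\fa_i-u-\fa_j)+(\delta_i-\delta_j)\ge\fa_i-u-\fa_j .
$$
Both sides are negative for $j<i$ and positive for $j>i$. Hence $(z-y_j)^{-1}\le(\fa_i-u-\fa_j)^{-1}$. For $j=M+1$ we have $\delta_i-\delta_j\ge\eps/2$, so these reciprocals differ by at least $c\eps/M^2$. By \eqref{eq:far} and Lemma \ref{lem:zeros},
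$$
\sum_{j\ne i}\frac1{z-y_j}-W'(z)\le-\frac{c\eps}{M^2}+O(M^{-4})\le-cM^{-9/4}.
$$

The left side is the derivative of $\log w$ with respect to the $i$th scaled coordinate. So removing $k$ boxes from row $i$ gives a partition $\mu\in\cA$ with
$$
\log w(\mu)-\log w(\lambda)\ge ck\tau M^{-9/4}\ge c\tau M^{15/4}.
$$
The partition $T_{k,1}\mu$ has size $n$. By Lemma \ref{lem:shift}, passing from $\mu$ to it lowers $\log w$ by at most $C\tau L^2M^3=C\tau M^{31/10}$. Thus $w(T_{k,1}\mu)>w(\lambda)$, which contradicts the maximality of $f^\lambda$.
\end{proof}

\section{Discrete Coulomb gases}\label{sec:gas}

Steps 1, 3 and 4 do not involve partitions. We use them to prove rigidity and edge universality for the Coulomb interaction on a lattice, to which the loop equations of \cite{BGG,GH} do not apply for general $\beta$.

Let $p,q$ be rational numbers with $q-p>1$, and let $N$ run through the integers with $pN,qN\in\bZ$. Let $V_0$ be a Lipschitz function on $[p,q]$. Choose integers $qN>x_1>\dots>x_N\ge pN$ with probability proportional to
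$$
\prod_{i<j}(x_i-x_j)^\beta\prod_ie^{-\beta NV_0(x_i/N)}.
$$
Let $\rho_0:[p,q]\to[0,1]$ be the constrained equilibrium density \cite{DS}. It is the probability density for which, with a suitable constant $\ell$, the function
$$
\Phi_0(x)=\int\log|x-y|\,\rho_0(y)\,dy-V_0(x)-\ell
$$
is nonnegative on $\supp\rho_0$ and nonpositive on $\supp(1-\rho_0)$.

\begin{thm}\label{thm:gas}
Let $0<\beta<\infty$.
\begin{enumerate}
\item[(i)] For every $m>0$ there is $C$ such that, with probability at least $1-N^{-m}$,
$$
\sup_x\Bigl|\#\{i:x_i\ge Nx\}-N\int_x^\infty\rho_0\Bigr|\le C\log^2N .
$$
\item[(ii)] Suppose also that $V_0\in C^2$, and that $x_*=\max\supp\rho_0<q$ is a regular edge, in the sense that for some $c_0,c>0$
$$
\rho_0(x_*-u)=\frac{c_0}\pi\sqrt u+O(u)\quad(u\downarrow0),\qquad\Phi_0(x)\le-c(x-x_*)^{3/2}\quad(x\ge x_*).
$$
Then $\bigl((c_0^2/N)^{1/3}(x_i-Nx_*)\bigr)_{i\ge1}$ converges in finite-dimensional distributions to the Airy$_\beta$ process.
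\end{enumerate}
\end{thm}

No assumption is made on the number of bands, on saturated regions, or on the other edges.

\begin{proof}
Step 1 applies with $I=[pN,qN]$ and $\rho(x)=\rho_0(x/N)$. We take $v=V$ equal to $NV_0(x/N)$ plus a constant, chosen so that $\Phi(x)=N\Phi_0(x/N)$. Use \eqref{eq:stable} with $s=C\log N$. Then Lemma \ref{lem:max}(iii) gives (i).

For (ii), put $\tau=(c_0^2/N)^{1/3}$, $M=\lfloor N^{1/100}\rfloor$, $y_i=\tau(x_i-Nx_*)$, and
$$
W(z)=NV_0\Bigl(x_*+\frac z{\tau N}\Bigr),\qquad r(u)=\tau^{-1}\rho_0\Bigl(x_*+\frac u{\tau N}\Bigr).
$$
Condition (a) follows from the assumption on $\rho_0$. Lemma \ref{lem:max}(ii) and the assumption on $\Phi_0$ give $y_1\le C\log^{2/3}N$ for an $s$-stable configuration. So (b) holds with probability at least $1-1/N$.

On a left neighbourhood of $x_*$ we have $0<\rho_0<1$, and hence $\Phi_0=0$. Since $\rho_0(x_*-u)\le C\sqrt u$, the left derivative of $\Phi_0$ at $x_*$ may be taken under the integral sign. This gives $V_0'(x_*)=\int\rho_0(y)(x_*-y)^{-1}dy$, that is, $W'(0)=\int r(u)|u|^{-1}du$. Since $W''=O(N^{-1/3})$, condition (c) holds.

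Given $(y_j)_{j>M}$ and the event $y_1<y_{M+1}+M$, the first $M$ points have the lattice law of Lemma \ref{lem:compare}(ii) with $\eta=\tau$. That lemma and Lemma \ref{lem:Airy} complete the proof.
\end{proof}

\end{document}
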